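\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Open Problem}
\newcommand{\coH}{\overline{H}}

\title{A Linear Clique Lower Bound\\ for Every Induced Pattern Detection Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every graph $H$ on $k$ vertices is at least as hard to detect, as an induced subgraph, as a clique on $(1/8-o(1))k$ vertices. The reduction is deterministic, runs in $O(n^2)$ time, and multiplies the number of vertices by at most $k$. For almost all patterns the constant $1/8$ improves to $1/2$.

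A long line of work ranks induced patterns by comparing them with cliques. No $k$-vertex pattern is harder than the $k$-clique, so our result locates every pattern in this hierarchy up to a factor of $8+o(1)$. Earlier reductions reached cliques of size $\Omega(k^{1/4})$ [Dalirrooyfard, Vassilevska Williams, FOCS 2022], or $\Omega(\sqrt{k})$ given the linear form of Hadwiger's conjecture. It follows that every pattern requires $n^{\Omega(k)}$ time under the Exponential Time Hypothesis, which is tight. This bound was known under a strengthening of the planted clique hypothesis [Manurangsi, Rubinstein, Schramm, ITCS 2021].

Earlier reductions write the clique instance on the edges of the pattern, or on those of its complement. Ours uses edges and non-edges at once. Instead of excluding unintended copies of the pattern, it ensures that each of them also reveals a clique.
\end{abstract}

\tableofcontents

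\section{Introduction}

Few questions about a large graph are as basic as whether it contains a given small configuration. Fix a \emph{pattern} graph $H$ on $k$ vertices. The \emph{induced $H$ detection} problem asks whether an $n$-vertex \emph{host} graph has $k$ vertices that induce a copy of $H$. Each pattern defines its own polynomial-time problem, and much work \cite{NP85,FKLL15,VWWY15,BKS18,DVV19,DV22,AAF25} has tried to read the exponent of this problem off the pattern.

The yardstick in this program is clique detection. Induced $H$ detection reduces to $k$-clique detection on $O(n)$ vertices \cite{NP85}. A reduction in the other direction, from $t$-clique, transfers to $H$ any lower bound that one believes for $t$-clique. Abboud, Akmal and Fischer \cite{AAF25} describe the goal as a hierarchy, in which $H$ lies on level $t$ if it has the same complexity as $t$-clique. They studied the bottom of this hierarchy and gave a combinatorial $O(n^{2.84})$-time algorithm for the induced $4$-cycle. Under the Boolean matrix multiplication hypothesis, this puts a four-vertex pattern strictly below the triangle.

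The present paper is about the hierarchy as a whole. A pattern can sit lower than its size suggests, and we ask how far this can go:
\begin{center}
\emph{Is every $k$-vertex pattern as hard to detect as a clique on $\Omega(k)$ vertices?}
\end{center}

The known bounds are far from linear. Dalirrooyfard, Vuong and Vassilevska Williams \cite{DVV19} showed that a pattern containing a clique or an independent set of size $t$ is as hard as $t$-clique. By Ramsey's theorem, this gives $t=\Omega(\log k)$ for all patterns. Assuming Hadwiger's conjecture, they also proved hardness with $t$ equal to the chromatic number of $H$ or of its complement $\coH$, which gives $t\ge\sqrt{k}$. Dalirrooyfard and Vassilevska Williams \cite{DV22} obtained $t=\Omega(k^{1/4})$ without any conjecture, using clique minors in the core of the pattern.\footnote{The core of a graph is a smallest subgraph to which the graph has a homomorphism.} Recent preprints refute Hadwiger's conjecture \cite{OAI26a} and prove it up to a constant factor \cite{OAI26b}. With the latter result, the same approach yields $t=\Omega(\sqrt{k})$.

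These arguments stop at $\sqrt{k}$ for a concrete reason. If $H$ consists of $\sqrt{k}$ disjoint cliques of size $\sqrt{k}$, then the cores of $H$ and of $\coH$ are both $\sqrt{k}$-cliques. Manurangsi, Rubinstein and Schramm \cite{MRS21} did obtain an $n^{\Omega(k)}$ time lower bound for all patterns, but from a new average-case assumption, the Strongish Planted Clique Hypothesis. Their result does not compare patterns with worst-case clique detection.

\paragraph{Our Results.}
We answer the question affirmatively. Call $H$ \emph{$t$-clique-hard} if $t$-clique detection on $n$ vertices reduces to induced $H$ detection on at most $kn$ vertices by a deterministic $O(n^2)$-time reduction. Our reductions are in fact projections; see Definition~\ref{def:hard}.

\begin{theorem}[All Patterns]\label{thm:all}
There is an absolute constant $K$ such that every graph on $k$ vertices is $t$-clique-hard for every positive integer
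\[
t\le \frac{k}{8}-K(k\log k)^{2/3}.
\]
\end{theorem}

So a pattern that is not $t$-clique-hard has at most $(8+o(1))t$ vertices. The theorem is best possible up to the constant factor, since every $k$-vertex pattern reduces to $k$-clique. For typical patterns we get within a factor of two.

\begin{theorem}[Almost All Patterns]\label{thm:random}
There is an absolute constant $K$ such that, with probability $1-o(1)$ as $k\to\infty$, a uniformly random graph on $k$ labeled vertices is $t$-clique-hard for every positive integer
\[
t\le \frac{k}{2}-K(k\log k)^{2/3}.
\]
\end{theorem}

For random patterns, the reductions in \cite{DVV19} and \cite{DV22} give cliques of size $\Theta(k/\log k)$ and $\Theta(k/\sqrt{\log k})$, respectively. The second quantity is the size of the largest clique minor of a random graph \cite{BCE80}. Theorem~\ref{thm:random} thus embeds a clique larger than any clique minor of the pattern or of its complement.

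Because the reduction is so simple, it transfers lower bounds in several models at once.

\begin{corollary}[Consequences]\label{cor:main}
Let $k$ be sufficiently large, let $H$ be any graph on $k$ vertices, and let $t=(1/8-o(1))k$ be the largest integer allowed by Theorem~\ref{thm:all}.
\begin{enumerate}
\item[(a)] For every graph $H'$ on at most $t$ vertices, induced $H'$ detection on $n$ vertices reduces in $O(n^2)$ time to induced $H$ detection on $O(n)$ vertices.
\item[(b)] Under the Exponential Time Hypothesis (ETH), induced $H$ detection has no $O(n^{\eta k})$-time algorithm, where $\eta>0$ is a constant independent of $H$ and $k$.
\item[(c)] Induced $H$ detection has no constant-depth circuits of size $O(n^{t/4})$.
\end{enumerate}
\end{corollary}

Our results are asymptotic in $k$. They give nothing new for small patterns, and they do not address whether the induced $4$-cycle can be detected in quadratic time, as asked in \cite{AAF25}.

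\subsection{Related Work}

Larger constants are known for special families. Induced paths and cycles on $k$ vertices are as hard as cliques of size $3k/4-O(1)$ \cite{DV22}, improving on \cite{FKLL15}. On the algorithmic side, every pattern other than the clique and the independent set can be detected combinatorially in $O(n^{k-1})$ time \cite{BKS18}.

Chen, Thurley and Weyer \cite{CTW08} proved W[1]-hardness of induced detection for every infinite class of patterns. For \emph{counting} induced copies, an $n^{\Omega(k)}$ bound under ETH holds for all patterns \cite{CDM17}. For detection, such a bound is known for random patterns, by combining the hardness of colorful subgraph detection \cite{CDNW25} with the fact that random graphs are cores; see \cite{Wan26}.

We borrow several ideas. Encoding a clique along a clique minor is standard \cite{Gro07,DVV19,DV22}. Our choice of a minimal placement is a variant of the core arguments in \cite{Gro07,Mar10,DV22}. Our templates are a form of the matrix partitions of Feder, Hell, Klein and Motwani \cite{FHKM03}. The halving step is the familiar proof that a family of $N$ bit strings has a member identified by $\log N$ of its coordinates; see \cite{KLRS96}. To our knowledge, what is new is to encode the instance in the difference between the pattern and a freely chosen default graph, and to force this difference to be large for every pattern.

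\section{Technical Overview}

Let $\Gamma$ be the graph in which we seek a $t$-clique. The proof has three steps:
\begin{enumerate}
\item We reduce the task to finding a \emph{template}, an object that depends only on $H$.
\item We force every placement of $H$ in the template to use many colors.
\item We adjust the template so that many colors yield a large clique minor.
\end{enumerate}

\subsection{Templates and Unintended Copies}

We start from a small \emph{default graph} $D$, whose vertices we call colors, and blow each color up into an independent set. Some pairs of colors are \emph{free}. Between these we flip adjacencies, in either direction, according to $\Gamma$. All other pairs are \emph{fixed}.

A copy of $H$ in such a host assigns a color $\pi(u)$ to each vertex $u$ of $H$. We call $\pi$ a \emph{placement}. The pairs on which $H$ differs from the default form the \emph{discrepancy graph} $F_\pi$, and all these pairs must have been flipped. If $F_\pi$ has a $K_t$-minor, we can arrange that all of them are flipped only when $\Gamma$ has a $t$-clique. The usual difficulty is that $H$ may also appear through another placement $\sigma$, which needs fewer flips.

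\paragraph{Structural Insight 1: Minimal Placements.}
In a host built around $\pi$, every copy of $H$ gives a color-preserving homomorphism $F_\sigma\to F_\pi$. We therefore choose $\pi$ minimal under such homomorphisms. Then there is also a homomorphism $F_\pi\to F_\sigma$, and composing with it turns the unintended copy into a clique of $\Gamma$.

\medskip
We have no control over which placement is minimal. So we need a template in which \emph{all} placements have large clique minors.

\subsection{Forcing Many Colors}

Take the vertices of $H$ as colors and split them into two sides $A$ and $B$. Pairs inside a side are fixed as in $H$, and pairs across are free. Two vertices that share a color must then be twins among the vertices placed on their side. Hence a placement with few colors splits $H$ into two parts with few twin classes.

\paragraph{Structural Insight 2: Two Kinds of Twins.}
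No vertex has both a twin in a graph and a twin in its complement. Suppose that both $H$ and $\coH$ split into two parts with fewer than $s$ twin classes each. Intersecting the two partitions shows that $k<8s$. So for $s\approx k/8$ we may assume, after complementing, that $H$ has no such split.

\medskip
This forces many colors on one side, whereas a clique minor needs many on both.

\paragraph{Structural Insight 3: One Class Short.}
Among partitions $S\sqcup S'$ in which $S'$ has fewer than $s$ twin classes, take one in which $S$ has as few classes as possible. Move the smallest class of $S$ to the other side, and \emph{pin} its colors so that each can be used only once. The first side is now one class short, so every placement needs $s$ colors on the second side. A placement with fewer than $s$ colors on the first side would give the excluded split, apart from the $O(1)$ pinned vertices.

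\subsection{Choosing the Default Graph}

It remains to choose $D$ on the free pairs. Different placements may want opposite values on a pair, so that either default leaves one of them without a discrepancy there.

\paragraph{Structural Insight 4: Siding with the Minority.}
When this happens, we fix the pair to the less popular value. This halves the number of placements and keeps at least one. There are at most $k^k$ placements, so we lose at most $k\log k$ of the $\Theta(k^2)$ free pairs. Each remaining free pair has a default from which every placement deviates.

\medskip
A color may hold several vertices, and these could have very different neighborhoods in $F_\pi$. We limit this in advance by fixing a sparse random set of pairs. The discrepancy graph of every placement then resembles a complete bipartite graph with $s$ colors on each side, and a random matching contracts it to a clique of size $s-o(k)$.

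\section{Preliminaries}

Logarithms are to base two. Constants hidden in running times and instance sizes may depend on the pattern. Constants in bounds on clique sizes are absolute.

\subsubsection*{Graph Notation}

All graphs are finite, simple and undirected. We write $G(u,v)=1$ if $u$ and $v$ are adjacent in $G$, and $G(u,v)=0$ otherwise. In particular, $G(u,u)=0$. Throughout, $H$ is the pattern, $V$ is its vertex set, and $k=|V|$. An \emph{induced copy} of $H$ in $G$ is an injective map $\phi\colon V\to V(G)$ with $G(\phi(u),\phi(v))=H(u,v)$ for all $u,v\in V$.

\subsubsection*{Reductions}

\begin{definition}[Clique Hardness]\label{def:hard}
The pattern $H$ is \emph{$t$-clique-hard} if a deterministic $O(n^2)$-time algorithm maps each graph $\Gamma$ on $n\ge1$ vertices to a graph $G$ on at most $kn$ vertices such that:
\begin{itemize}
\item $G$ has an induced copy of $H$ if and only if $\Gamma$ has a $t$-clique; and
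\item the map is a \emph{projection}: for each $n$, the vertex set of $G$ is fixed, and each adjacency bit of $G$ is a constant, an adjacency bit of $\Gamma$, or the negation of one.
\end{itemize}
\end{definition}

Complementing $G$ shows that $H$ is $t$-clique-hard if and only if $\coH$ is.

\subsubsection*{Twins}

For $S\subseteq V$, two vertices $u,v\in S$ are \emph{twins in $H[S]$} if $H(u,w)=H(v,w)$ for all $w\in S$. This is an equivalence relation, and taking $w=v$ shows that twins are non-adjacent. Let $c_H(S)$ be the number of its classes, with $c_H(\emptyset)=0$.

\begin{observation}[Twin Classes]\label{obs:twins}
Let $S,T\subseteq V$.
\begin{enumerate}
\item[(a)] If $f\colon S\to T$ satisfies $H(f(u),f(v))=H(u,v)$ for all $u,v\in S$, then $c_H(S)\le c_H(T)$ and $c_H(S)\le|f(S)|$. In particular, $c_H$ is monotone under inclusion.
\item[(b)] If $Y$ is a twin class of $H[S]$, then $c_H(S\setminus Y)<c_H(S)$.
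\item[(c)] We have $|S|\le c_H(S)+c_{\coH}(S)$.
\end{enumerate}
\end{observation}

\begin{proof}
For (a), suppose that $f(u)$ and $f(v)$ are twins in $H[T]$. Then for every $w\in S$,
\[
H(u,w)=H(f(u),f(w))=H(f(v),f(w))=H(v,w).
\]
So $f$ sends vertices in different classes of $H[S]$ to different classes of $H[T]$, and hence to different vertices.

Part (b) holds because twins remain twins when other vertices are deleted.

For (c), suppose that $u$ has a twin $v\ne u$ in $H[S]$ and a twin $w\ne u$ in $\coH[S]$. Then $H(u,v)=0$ and $H(u,w)=1$, so $v\ne w$. The first twin relation gives $H(v,w)=H(u,w)=1$. The second gives $\coH(w,v)=\coH(u,v)=1$, a contradiction. Thus every vertex of $S$ forms a class on its own in $H[S]$ or in $\coH[S]$.
\end{proof}

\section{Reduction from Templates}\label{sec:reduction}

This section gives a condition for clique hardness that refers only to the pattern.

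\begin{definition}[Templates and Placements]\label{def:template}
A \emph{template} consists of a finite set $C$ of \emph{colors}, a set $P\subseteq C$ of \emph{pinned} colors, a set $\Phi$ of \emph{free} unordered pairs of distinct colors, and a \emph{default graph} $D$ on $C$. The other pairs of distinct colors are \emph{fixed}. A \emph{placement} of $H$ is a map $\pi\colon V\to C$ such that
\begin{enumerate}
\item every pinned color has at most one preimage, and
\item $H(u,v)=D(\pi(u),\pi(v))$ whenever $\{\pi(u),\pi(v)\}\notin\Phi$.
\end{enumerate}
The \emph{discrepancy graph} $F_\pi$ has vertex set $V$, and $uv$ is an edge of $F_\pi$ if $H(u,v)\ne D(\pi(u),\pi(v))$.
\end{definition}

The second condition includes the case $\pi(u)=\pi(v)$. It says that the ends of each edge of $F_\pi$ receive a free pair of colors. Note that the set of placements does not depend on the values of $D$ on free pairs.

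\begin{definition}[Colored Minors]
A \emph{colored $K_t$-minor} of a placement $\pi$ consists of pairwise disjoint sets $X_1,\dots,X_t\subseteq C\setminus P$ such that the \emph{branch sets} $W_i=\pi^{-1}(X_i)$ are nonempty, induce connected subgraphs of $F_\pi$, and are pairwise joined by edges of $F_\pi$.
\end{definition}

\begin{lemma}[Template Reduction]\label{lem:reduction}
Suppose that a template has at least one placement of $H$, and that every placement has a colored $K_t$-minor. Then $H$ is $t$-clique-hard.
\end{lemma}

\begin{proof}
For placements $\sigma$ and $\pi$, write $\sigma\preceq\pi$ if some map $\alpha\colon V\to V$ satisfies $\pi\circ\alpha=\sigma$ and sends edges of $F_\sigma$ to edges of $F_\pi$. This is a reflexive and transitive relation on a finite nonempty set. So we can choose a placement $\pi$ such that
\begin{equation}\label{eq:minimal}
\sigma\preceq\pi\quad\text{implies}\quad\pi\preceq\sigma\qquad\text{for every placement }\sigma.
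\end{equation}
Let $X_1,\dots,X_t$ be a colored $K_t$-minor of $\pi$, with branch sets $W_1,\dots,W_t$. These choices depend only on $H$ and the template.

Let $\Gamma$ be the input graph, and let $x_0$ be its first vertex. For colors $a,b$ and vertices $x,y$ of $\Gamma$, call $(a,x)$ and $(b,y)$ \emph{compatible} if the following two conditions hold:
\begin{itemize}
\item if $a,b\in X_i$ for some $i$, then $x=y$; and
\item if $a\in X_i$ and $b\in X_j$ for some $i\ne j$, then $xy$ is an edge of $\Gamma$.
\end{itemize}

The host $G$ has a vertex $(u,x)$ for each $u\in V$ and $x\in V(\Gamma)$, except that we keep only $(u,x_0)$ when $\pi(u)$ is pinned. Call two vertices $(u,x)$ and $(v,y)$ \emph{flipped} if $uv$ is an edge of $F_\pi$ and the pairs $(\pi(u),x)$ and $(\pi(v),y)$ are compatible. Set
\begin{equation}\label{eq:host}
G\big((u,x),(v,y)\big)=
\begin{cases}
1-D(\pi(u),\pi(v)) & \text{if the two vertices are flipped,}\\
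D(\pi(u),\pi(v)) & \text{otherwise.}
\end{cases}
\end{equation}
This defines a simple graph on at most $kn$ vertices. The construction is a projection and takes $O(n^2)$ time.

\begin{claim}[Completeness]
If $\Gamma$ has a $t$-clique, then $G$ has an induced copy of $H$.
\end{claim}

\begin{proof}
Let $x_1,\dots,x_t$ be the clique. Put $z(u)=x_i$ for $u\in W_i$, and put $z(u)=x_0$ for all other $u\in V$. No color in any $X_i$ is pinned, so each $(u,z(u))$ is a vertex of $G$. All pairs $(\pi(u),z(u))$ are compatible with each other. Hence $(u,z(u))$ and $(v,z(v))$ are flipped exactly when $uv$ is an edge of $F_\pi$. By \eqref{eq:host} and the definition of $F_\pi$, their adjacency bit is $H(u,v)$.
\end{proof}

\begin{claim}[Soundness]
If $G$ has an induced copy of $H$, then $\Gamma$ has a $t$-clique.
\end{claim}

\begin{proof}
Write the copy as $\phi(w)=(\alpha(w),\xi(w))$, and let $\sigma=\pi\circ\alpha$. By \eqref{eq:host}, for all $w,w'\in V$,
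\begin{equation}\label{eq:flip}
H(w,w')\ne D(\sigma(w),\sigma(w'))\quad\Longleftrightarrow\quad\phi(w)\text{ and }\phi(w')\text{ are flipped.}
\end{equation}
When this holds, $\alpha(w)\alpha(w')$ is an edge of $F_\pi$, and so $\{\sigma(w),\sigma(w')\}$ is free. Moreover, for each pinned color $a$, the host has at most one vertex $(u,x)$ with $\pi(u)=a$. Since $\phi$ is injective, $\sigma$ uses $a$ at most once. Thus $\sigma$ is a placement, and $\alpha$ shows that $\sigma\preceq\pi$.

By \eqref{eq:minimal}, there is a map $\beta\colon V\to V$ with $\sigma\circ\beta=\pi$ that sends edges of $F_\pi$ to edges of $F_\sigma$. Let $z=\xi\circ\beta$, and consider an edge $uv$ of $F_\pi$. Then $\beta(u)\beta(v)$ is an edge of $F_\sigma$, so $\phi(\beta(u))$ and $\phi(\beta(v))$ are flipped by \eqref{eq:flip}. Since $\pi\circ\alpha\circ\beta=\pi$, this shows that $(\pi(u),z(u))$ and $(\pi(v),z(v))$ are compatible.

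Each $W_i$ is connected in $F_\pi$, so $z$ takes a single value $x_i$ on it. For $i\ne j$, an edge of $F_\pi$ joins $W_i$ and $W_j$, so $x_ix_j$ is an edge of $\Gamma$. Hence $x_1,\dots,x_t$ form a $t$-clique.
\end{proof}

The two claims prove the lemma.
\end{proof}

\section{Template Construction}\label{sec:construction}

We now build templates that satisfy the hypothesis of Lemma~\ref{lem:reduction}. Section~\ref{sec:frames} forces placements to use many colors, and Section~\ref{sec:minors} turns these colors into a minor.

\subsection{Robust Frames}\label{sec:frames}

\begin{definition}[Frames]
A \emph{frame} of $H$ is a triple $(A,B,P)$ with $V=A\sqcup B$ and $P\subseteq V$. A map $\pi\colon V\to V$ \emph{respects} the frame if
\begin{enumerate}
\item every element of $P$ has at most one preimage, and
\item $H(\pi(u),\pi(v))=H(u,v)$ whenever $\pi(u)$ and $\pi(v)$ are both in $A$ or both in $B$.
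\end{enumerate}
The frame is \emph{$s$-robust} if the image of every such map contains at least $s$ elements of $A\setminus P$ and at least $s$ elements of $B\setminus P$.
\end{definition}

The identity respects every frame. If $\pi$ respects the frame and $T$ is a subset of $A$ or of $B$, then Observation~\ref{obs:twins}(a) gives
\begin{equation}\label{eq:pullback}
c_H(\pi^{-1}(T))\le c_H(T)\qquad\text{and}\qquad c_H(\pi^{-1}(T))\le|\pi(V)\cap T|.
\end{equation}

\begin{lemma}[Frame or Cover]\label{lem:winwin}
For every positive integer $s$, at least one of the following holds:
\begin{enumerate}
\item[(i)] $H$ has an $(s-k/s)$-robust frame.
\item[(ii)] There are disjoint sets $S_1,S_2\subseteq V$, with $c_H(S_1)<s$ and $c_H(S_2)<s$, that together contain all but at most $k/s$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Among all partitions $V=S\sqcup S'$ with $c_H(S')<s$, choose one that minimizes $c_H(S)$. Such partitions exist, as $S'$ may be empty. If $c_H(S)<s$, then (ii) holds. Otherwise, let $P$ be a smallest twin class of $H[S]$, so that $|P|\le k/s$. Consider the frame $(A,B,P)$ with
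\[
A=S\setminus P\qquad\text{and}\qquad B=S'\cup P.
\]

Let $\pi$ respect this frame. By \eqref{eq:pullback} and Observation~\ref{obs:twins}(b),
\[
c_H(\pi^{-1}(A))\le c_H(A)<c_H(S).
\]
The sets $\pi^{-1}(A)$ and $\pi^{-1}(B)$ partition $V$, so the choice of $S$ forces $c_H(\pi^{-1}(B))\ge s$. By \eqref{eq:pullback}, the image of $\pi$ contains at least $s$ elements of $B$. At least $s-k/s$ of them lie outside $P$.

If the image of every respecting map also contains at least $s$ elements of $A$, then (i) holds, because $A$ is disjoint from $P$. Otherwise, take a respecting map $\pi$ for which this fails, and put $S_1=\pi^{-1}(A)$ and $S_2=\pi^{-1}(S')$. By \eqref{eq:pullback}, we have $c_H(S_1)<s$ and $c_H(S_2)\le c_H(S')<s$. The remaining vertices form $\pi^{-1}(P)$, which has size at most $|P|\le k/s$. So (ii) holds.
\end{proof}

\begin{lemma}[Frames for All Patterns]\label{lem:frames-all}
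If $k\ge120$, then $H$ or $\coH$ has a $(k/8-13)$-robust frame.
\end{lemma}

\begin{proof}
Let $s=\lfloor k/8\rfloor-2$. Then $s\ge k/8-3\ge k/10$, so $k/s\le10$ and $s-k/s\ge k/8-13$. Apply Lemma~\ref{lem:winwin} to both $H$ and $\coH$. If (i) holds for either graph, we are done.

Otherwise, (ii) gives sets $S_1,S_2$ for $H$ and sets $T_1,T_2$ for $\coH$. The four intersections $S_i\cap T_j$ contain all but at most $20$ vertices. By Observation~\ref{obs:twins}(c) and monotonicity,
\[
|S_i\cap T_j|\le c_H(S_i)+c_{\coH}(T_j)\le2(s-1).
\]
Hence $k\le20+8(s-1)\le k-4$, a contradiction.
\end{proof}

\begin{lemma}[Frames for Random Patterns]\label{lem:frames-random}
With probability $1-o(1)$, a uniformly random graph $H$ on $V$ has a $(k/2-O(\log k))$-robust frame.
\end{lemma}

\begin{proof}
Let $d=\lceil5\log k\rceil+1$. We first show that, with probability $1-o(1)$,
\begin{equation}\label{eq:deficiency}
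c_H(S)>|S|-d\qquad\text{for all }S\subseteq V.
\end{equation}
Suppose that $S$ violates this, and choose a representative of each twin class of $H[S]$. There are $d$ distinct non-representatives $u_1,\dots,u_d\in S$. Their representatives $w_1,\dots,w_d$, which need not be distinct, satisfy
\[
H(u_i,u_j)=H(w_i,u_j)=H(w_i,w_j)\qquad\text{for all }i<j.
\]
Now fix any distinct $u_1,\dots,u_d$ and any $w_1,\dots,w_d$ outside $\{u_1,\dots,u_d\}$. The $\binom d2$ bits $H(u_i,u_j)$ are uniform, independent, and independent of the bits $H(w_i,w_j)$. A union bound shows that \eqref{eq:deficiency} fails with probability at most $k^{2d}\,2^{-d(d-1)/2}\le k^{-d/2}$.

Assume \eqref{eq:deficiency}, and take a frame $(A,B,\emptyset)$ with $|A|,|B|\ge\lfloor k/2\rfloor$. Let $\pi$ respect it. By \eqref{eq:pullback} and \eqref{eq:deficiency}, we have $|\pi^{-1}(B)|<|B|+d$, and so $|\pi^{-1}(A)|>|A|-d$. The same two facts now give $|\pi(V)\cap A|>|A|-2d$. The argument for $B$ is symmetric. So the frame is $(\lfloor k/2\rfloor-2d)$-robust.
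\end{proof}

\subsection{From Frames to Clique Minors}\label{sec:minors}

\begin{lemma}[Templates from Frames]\label{lem:template}
Let $k\ge16$, and suppose that $H$ has an $s$-robust frame with $s\ge k/10$. Then there is a template that has at least one placement of $H$, and in which every placement has a colored $K_t$-minor for every positive integer
\[
t\le s-1000(k\log k)^{2/3}.
\]
\end{lemma}

\begin{proof}
Let $(A,B,P)$ be the frame, and put $\gamma=(k\log k)^{1/3}$. Since $k\ge16$, we have $\gamma\ge\log k\ge1$.

We start from the template with color set $V$, pinned set $P$ and default graph $H$, in which the free pairs are the pairs in $A\times B$. Its placements are exactly the maps that respect the frame. We modify it in four steps. No step creates a new placement, so all placements continue to respect the frame.

For a map $\pi\colon V\to V$ and a pair $(a,b)\in A\times B$, the \emph{block} of $(a,b)$ is $\pi^{-1}(a)\times\pi^{-1}(b)$. The pair is \emph{mixed} for $\pi$ if $H$ takes both values $0$ and $1$ on this block. A fixed pair is never mixed for a placement.

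\medskip\noindent\textbf{Step 1: Limiting mixed pairs.}
Draw $\lceil k\gamma\rceil$ pairs from $A\times B$, independently and uniformly. Consider a map with more than $k\gamma^2$ mixed pairs. Each draw hits one of them with probability greater than $\gamma^2/k$. So the probability that all draws miss is less than
\[
\exp\!\big(-(\gamma^2/k)\cdot k\gamma\big)=\exp(-k\log k)\le k^{-k}.
\]
There are $k^k$ maps from $V$ to $V$. Hence some outcome of the draws contains a mixed pair of every map that has more than $k\gamma^2$ of them.

Make the pairs in this outcome fixed, keeping their default values. The identity is still a placement. From now on, every placement has at most $k\gamma^2$ mixed pairs.

\medskip\noindent\textbf{Step 2: Discarding colors.}
Choose a placement whose image $C$ is as small as possible, and restrict the template to the colors in $C$. The chosen placement survives. By minimality, every surviving placement has image exactly $C$, so the block of each pair of remaining colors is nonempty. By robustness, $C$ contains at least $s$ unpinned colors from each of $A$ and $B$.

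\medskip\noindent\textbf{Step 3: Halving.}
For a free pair $(a,b)$ and a bit $e$, let $\Pi_e(a,b)$ be the set of current placements for which $H$ equals $e$ on the whole block of $(a,b)$. The sets $\Pi_0(a,b)$ and $\Pi_1(a,b)$ are disjoint, because blocks are nonempty.

While there is a free pair $(a,b)$ for which both sets are nonempty, choose $e$ with $|\Pi_e(a,b)|\le|\Pi_{1-e}(a,b)|$. Make $(a,b)$ fixed and set $D(a,b)=e$. The new set of placements is $\Pi_e(a,b)$, which is nonempty and at most half as large as the previous set. So the process stops after at most $\log(k^k)=k\log k$ rounds.

\medskip\noindent\textbf{Step 4: Setting the defaults.}
Every remaining free pair $(a,b)$ now has a bit $e$ with $\Pi_e(a,b)=\emptyset$. Set $D(a,b)=e$. This does not change the set of placements, and it completes the template.

\begin{claim}[Discrepancy on Free Pairs]\label{clm:free}
Let $\pi$ be a placement and let $(a,b)$ be a free pair. Then the block of $(a,b)$ contains an edge of $F_\pi$. If $(a,b)$ is not mixed for $\pi$, then every pair in the block is an edge of $F_\pi$.
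\end{claim}

\begin{proof}
By Step 4, $H$ differs from $D(a,b)$ somewhere on the block. If the pair is not mixed, then $H$ is constant on the block, and so it differs from $D(a,b)$ everywhere on it.
\end{proof}

\noindent\textbf{Finding the minor.}
Let $Z$ be the set of pairs in $A\times B$ that were fixed in Steps 1 and 3. Then
\[
|Z|\le\lceil k\gamma\rceil+k\log k\le3k\gamma.
\]
Let $\pi$ be any placement, and put $m=\lceil s\rceil\ge2$. Choose $m$ unpinned colors in $C\cap A$ and $m$ unpinned colors in $C\cap B$, and take a uniformly random perfect matching between them. We count two kinds of defects.
\begin{itemize}
\item A matched pair is \emph{bad} if it lies in $Z$ or is mixed for $\pi$. Any given pair is matched with probability at most $1/m$. So the expected number of bad pairs is at most $(|Z|+k\gamma^2)/m\le40\gamma^2$.
\item Two distinct matched pairs $(a,b)$ and $(a',b')$ \emph{conflict} if both $(a,b')$ and $(a',b)$ lie in $Z$. A conflict is determined by these two members of $Z$, and any two members produce one with probability at most $1/(m(m-1))$. So the expected number of conflicts is at most
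\[
\binom{|Z|}{2}\frac{1}{m(m-1)}\le\frac{|Z|^2}{m^2}\le900\gamma^2.
\]
\end{itemize}
Both estimates use $m\ge k/10$. Take a matching with at most $940\gamma^2$ defects. Delete its bad pairs, and delete one pair from each conflict. At least $s-940\gamma^2\ge t$ pairs remain. Let $(a_1,b_1),\dots,(a_t,b_t)$ be $t$ of them, and put $X_i=\{a_i,b_i\}$.

Each $(a_i,b_i)$ is free and not mixed. By Claim~\ref{clm:free}, the nonempty sets $\pi^{-1}(a_i)$ and $\pi^{-1}(b_i)$ are completely joined in $F_\pi$, so $\pi^{-1}(X_i)$ is connected. For $i\ne j$, at least one of $(a_i,b_j)$ and $(a_j,b_i)$ is free, because no conflict remains. By Claim~\ref{clm:free}, an edge of $F_\pi$ joins $\pi^{-1}(X_i)$ and $\pi^{-1}(X_j)$. Thus $X_1,\dots,X_t$ form a colored $K_t$-minor of $\pi$.
\end{proof}

Randomness enters only the existence proofs. Given $H$ and $t$, a suitable template, a minimal placement and its minor can all be found by exhaustive search, in time that depends only on $k$.

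\section{Hardness of Induced Pattern Detection}

\subsection{Final Reduction}

The main theorems now follow by combining Sections~\ref{sec:reduction} and~\ref{sec:construction}.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Take $K=1013$. For $k<520$, no positive integer $t$ satisfies the inequality in the theorem, so assume that $k\ge520$. Then $s=k/8-13$ is at least $k/10$. By Lemma~\ref{lem:frames-all}, $H$ or $\coH$ has an $s$-robust frame. Clique hardness is invariant under complementation, so we may assume that $H$ has one.

Every $t$ allowed by the theorem satisfies $t\le s-1000(k\log k)^{2/3}$. Lemma~\ref{lem:template} gives a template that has a placement, and in which all placements have colored $K_t$-minors. By Lemma~\ref{lem:reduction}, $H$ is $t$-clique-hard.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
By Lemma~\ref{lem:frames-random}, with probability $1-o(1)$ the pattern has an $s$-robust frame with $s=k/2-O(\log k)$. For large $k$ we have $s\ge k/10$, so Lemmas~\ref{lem:template} and~\ref{lem:reduction} apply.
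\end{proof}

\subsection{Consequences}

We use two published results. First, ETH implies that for some $\delta>0$, the $3$-colorability of $N$-vertex graphs cannot be decided in $O(2^{\delta N})$ time \cite{IPZ01}. Second, for fixed $t\ge3$, constant-depth circuits for $t$-clique on $n$-vertex graphs require size $\omega(n^{t/4})$ \cite{Ros08}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (a), let $t'=|V(H')|\le t$. Induced $H'$ detection on $n$ vertices reduces in $O(n^2)$ time to $t'$-clique detection on $t'n$ vertices \cite{NP85}. By Theorem~\ref{thm:all}, $H$ is $t'$-clique-hard.

For (b), we use the standard reduction from $3$-coloring. Split an $N$-vertex instance into $t$ groups of at most $\lceil N/t\rceil$ vertices. Create a vertex for each proper coloring of each group. Join two colorings of different groups if their union is proper. The resulting graph has $n=O(3^{N/t})$ vertices, and it has a $t$-clique if and only if the instance is $3$-colorable.

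For large $k$ we have $k\le9t$. An $O(n^{\eta k})$-time algorithm for $H$ would therefore decide $3$-colorability in time
\[
3^{\max\{2/t,\;9\eta\}N}\cdot N^{O(1)}.
\]
With $\eta=\delta/20$ and $k$ large, this is $O(2^{\delta N})$, contradicting ETH.

For (c), compose a circuit for $H$ with the projection from Theorem~\ref{thm:all}. This gives a constant-depth circuit of size $O(n^{t/4})$ for $t$-clique, contradicting \cite{Ros08}. The same transfer was used in \cite{DVV19}.
\end{proof}

\section{Conclusion}

We have shown that the number of vertices of a pattern determines its position in the clique hierarchy up to a constant factor. What remains is the constant. Our factor $1/8$ comes entirely from Lemma~\ref{lem:frames-all}, and we do not know a family of patterns for which it is tight.

\begin{problem}
Is every $k$-vertex pattern $(1/2-o(1))k$-clique-hard?
\end{problem}

The discrepancy graphs that we construct are bipartite, so their clique minors have at most $k/2+1$ branch sets. Improving the constant in Theorem~\ref{thm:random} therefore needs a different kind of template, or a different encoding.

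\begin{problem}
Are almost all $k$-vertex patterns $(1-o(1))k$-clique-hard? Or is there an $\varepsilon>0$ such that infinitely many patterns have combinatorial algorithms running in $O(n^{(1-\varepsilon)k})$ time?
\end{problem}

Finally, our error term hides all information about the lowest levels of the hierarchy. The hypothesis of Lemma~\ref{lem:reduction} has no error term, however, and for a given template it can be checked by a finite computation.

\begin{problem}
Do templates give new lower bounds for small patterns, such as the induced path and the induced cycle on six vertices?
\end{problem}

\end{document}
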